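\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\bas}{\mathrm{bas}}
\newcommand{\tor}{\mathrm{tor}}\newcommand{\ad}{\mathrm{ad}}
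\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbb A}\newcommand{\BP}{\mathbb P}
\newcommand{\BJ}{\mathbb J}\newcommand{\BB}{\mathbb B}
\newcommand{\eG}{\mathsf G}\newcommand{\eK}{\mathsf K}
\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\sS}{\mathscr S}\newcommand{\sP}{\mathscr P}
\newcommand{\bW}{\mathbf W}\newcommand{\sd}{\blacklozenge}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Projective integral models of Shimura varieties]{Projective integral models of Shimura varieties and the conjecture of Pappas and Rapoport}
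\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct normal projective integral models of the minimal compactifications of Shimura varieties of every type, at every prime and every parahoric level. The complement of the boundary is a canonical integral model in the sense of Pappas and Rapoport. This proves their conjecture, and shows that canonical integral models are quasi-projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Shimura datum $(\eG,X)$ determines a tower of quasi-projective varieties $\Sh_\eK(\eG,X)$ over its reflex field, together with their projective minimal compactifications $\Sh^*_\eK(\eG,X)$. Fix a prime $p$ and a $p$-adic completion $E$ of the reflex field. Let $\CG$ be a parahoric model of $G=\eG_{\Q_p}$, and consider levels $\eK=KK^p$ with $K=\CG(\Z_p)$ and $K^p$ sufficiently small. As in \cite{PR}, we assume throughout that the connected center of $\eG$ has the same split rank over $\Q$ as over $\mathbb R$.

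When the Shimura variety is related to a moduli space of abelian varieties, one obtains a model over $O_E$ from the Siegel moduli scheme. One obtains a projective compactification of this model from the positivity of the Hodge bundle of semi-abelian schemes. For the other Shimura varieties, among them those of type $E_6$ and $E_7$, no family of motives is known. There is, however, always a $\CG$-shtuka $\sP_{\eK,E}$ over $\Sh_\eK(\eG,X)_E$. Pappas and Rapoport used it to say what the right integral model is. In this paper we show that the shtuka also suffices to construct this model and to compactify it.

\subsection{Results on integral models}

Let $\mu$ be the Hodge cocharacter, let $k$ be the residue field of $\breve E$, and let $\CM^{\rm int}_{\CG,b,\mu}$ denote Scholze's integral local Shimura variety.

\begin{conjecture}[{\cite[Conj.~4.2.2]{PR}}]\label{conj}
There are normal schemes $\sS_\eK$, flat, separated and of finite type over $O_E$, with generic fiber $\Sh_\eK(\eG,X)_E$ and proper if the latter is, such that the prime-to-$p$ Hecke maps extend to finite \'etale morphisms and the following hold.
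\begin{itemize}
\item[a)] For each discrete valuation ring $R$ of mixed characteristic over $O_E$, we have $(\varprojlim_{K^p}\sS_\eK)(R)=(\varprojlim_{K^p}\sS_\eK)(R[1/p])$.
\item[b)] The shtuka $\sP_{\eK,E}$ extends to a $\CG$-shtuka $\sP_\eK$ over $\sS_\eK$.
\item[c)] Let $x\in\sS_\eK(k)$, and let $b_x$ be the Frobenius of $x^*\sP_\eK$. The formal completion of $\CM^{\rm int}_{\CG,b_x,\mu}$ at its base point is isomorphic to $\Spd\widehat\CO_{\sS_\eK,x}$, compatibly with the shtukas.
\end{itemize}
\end{conjecture}

Such a system is unique \cite[Thm.~4.2.4]{PR}. Our main result is the following.

\begin{theorem}[see \S\ref{ss:end}]\label{main}
For every $(\eG,X)$, every $p$ and every parahoric $\CG$, there is a system of normal, flat and projective $O_E$-schemes $\sS^*_\eK$ with generic fiber $\Sh^*_\eK(\eG,X)_E$ which has the following properties.
\begin{itemize}
\item[(i)] The prime-to-$p$ Hecke maps extend to finite morphisms. A power of the Griffiths bundle of a faithful representation of $\eG$ extends to an ample line bundle on $\sS^*_\eK$.
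\item[(ii)] Let $\sS_\eK\subset\sS^*_\eK$ be the complement of the Zariski closure of the boundary of $\Sh^*_\eK(\eG,X)_E$. Then the $\sS_\eK$ satisfy Conjecture \ref{conj}.
\end{itemize}
In particular, Conjecture \ref{conj} is true, and the canonical integral models are quasi-projective.
\end{theorem}

Let us compare this with earlier work. Pappas and Rapoport proved their conjecture for data of Hodge type when $\CG$ is a connected stabilizer \cite[Thm.~1.3.2]{PR}. Daniels, van Hoften, Kim and Zhang \cite{DHKZ} removed the condition on $\CG$. Daniels \cite{Da} treated tori, and Daniels and Youcis \cite{DY} treated data of abelian type, in all cases if $p>2$. Compactifications of these models are studied in \cite{Ma} and \cite{MW}. Beyond abelian type, Bakker, Shankar and Tsimerman \cite{BST} obtained canonical models for all sufficiently large $p$ by spreading out. Madapusi and Youcis \cite{MY} treat hyperspecial level, for $p>2$ in the pre-abelian case and for large $p$ in general. With the work of Takaya \cite{Ta}, this extends to parahorics contained in such a hyperspecial subgroup. Theorem \ref{main} has no condition on the type, on the prime, or on the ramification of $G$, and its proof does not use abelian varieties. We do not describe the stratification of the boundary of $\sS^*_\eK$, and we do not discuss whether $\sS^*_\eK$, like $\sS_\eK$, is independent of the choices made.

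\subsection{Results on the special fiber}

Let us describe the proof. By the d\'evissage of \cite{PR} and \cite{DHKZ}, we may enlarge $\eG$. We pass to a Weil restriction from a totally real field which is large at $p$, and call the resulting data \emph{of induced type}. For these, the non-basic locus in the flag variety $\CF$ has codimension at least $2$. Let $\CX\to\CF$ be the Hodge--Tate period map on the minimal compactification at infinite level.

\begin{theorem}[see Theorem \ref{descent}]\label{intro2}
For data of induced type, $\CX$ descends along $\CF\to\Bun_G$ to a $v$-stack $\CI\to\Bun_G$.
\end{theorem}

The codimension estimate is used twice. It shows that the basic period domain contains many projective lines, which gives the descent over the basic locus. It also gives a Hartogs theorem, which extends the descent datum to all of $\CX$, including the boundary.

\begin{theorem}[see Theorem \ref{models}]\label{intro3}
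For data of induced type and an algebraically closed field $\kappa\supset k$, the set $\sS^*_\eK(\kappa)$ is the set of isomorphism classes of $\Spd\kappa$-points of $\CI\times_{\Bun_G}\Sht_{\CG,\mu}$.
\end{theorem}

The main work lies in this theorem. Since $\CI$ does not depend on a leg, an automorphic form can be expanded as a Witt vector. The coefficients give an affine chart for the special fiber of $\CI\times_{\Bun_G}\Sht_{\CG,\mu}$. We prove that this special fiber is separated, also along the boundary (Theorem \ref{sep}). It follows that the Griffiths bundle extends to a line bundle on some projective model of $\Sh^*_\eK$. We prove that this line bundle is semiample (Theorem \ref{semiample}), and $\sS^*_\eK$ is the resulting contraction.

Several ideas come from elsewhere. The stack $\CI$ is a compactified Igusa stack. These stacks and the fiber product formula were conjectured by Scholze, and were constructed from abelian varieties in \cite{Zh} and \cite{DHKZ2}. The passage to a Weil restriction goes back to Piatetski-Shapiro and Borovoi; see also \cite{HS} and \cite{MY}. Our charts are modelled on the splitting models of \cite{PR2}. Constructing the minimal compactification by semiampleness is the method of Faltings and Chai. The semiampleness of the Griffiths bundle in complex Hodge theory is proved in \cite{BFMT}, and its positivity for $F$-zips has been studied by Brunebarbe, Goldring, Koskivirta and Stroh. Lemma \ref{big} follows the pattern of Koll\'ar's ampleness lemma \cite{Ko1}. The use of alterations in \S\ref{ss:ext} is close to \cite{IM}.

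\medskip
\noindent{\bf Notations.} We follow \cite{PR} for shtukas, and write $(\ )^\sd$ for the small diamond functor. All $v$-stacks, and all products without subscript, are taken over $\Spd k$. We let $C$ be a completed algebraic closure of $\breve E$. The letter $C'$ denotes a variable algebraically closed non-archimedean field, and $\kappa$ a variable algebraically closed field over $k$. We identify rigid spaces with their diamonds. We write $\phi$ for the Frobenius of the Witt vectors $W(R)$, and $LG$, $L^+\CG$ for the Witt vector loop groups over $k$.

\section{Shimura varieties of induced type}

\subsection{Definition}

Let $(\eG_0,X_0)$ be a Shimura datum. Let $\eG_0\to T_0$ be its largest $\Q$-split quotient torus; the kernel is connected. Let $F$ be a totally real field of degree $e$ such that $L=F\otimes\Q_p$ is a field, is Galois over $\Q_p$, and splits $\eG_0$. Let $\CH$ be a reductive $O_L$-model of $\eG_{0,L}$. Put
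\[
\eG=\Res_{F/\Q}\eG_{0,F}\times_{\Res_{F/\Q}T_0}T_0,\qquad
\CG=\Res_{O_L/\Z_p}\CH\times_{\Res_{O_L/\Z_p}T_0}T_0 ,
\]
and let $X$ be the conjugacy class containing $X_0$. Then $(\eG,X)$ is a Shimura datum which again satisfies our condition on the center. The group $G$ is quasi-split, and $\CG$ is a stabilizer group scheme with connected fibers. The cocharacter $\mu$ has components $\mu_1,\dots,\mu_e$, indexed by the embeddings $L\to C$. We regard them as cocharacters of $\CH$.

\begin{definition}
Such a triple $(\eG,X,\CG)$ is \emph{of induced type} if the image of $\mu$ in $\pi_1(G_\ad)_{\Gal(\bar\Q_p/\Q_p)}=\pi_1(\eG_{0,\ad})$ is zero.
\end{definition}

\begin{lemma}\label{embed}
Let $\CG_0$ be a parahoric model of $\eG_{0,\Q_p}$. There is a triple of induced type such that $\CG(\breve\Z_p)\cap\eG_0(\breve\Q_p)$ is the stabilizer of a point of the extended building whose connected stabilizer is $\CG_0$.
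\end{lemma}

\begin{proof}
Choose a point $x$ with rational coordinates in the facet of $\CG_0$. Over a sufficiently ramified Galois splitting field $L$, it becomes a hyperspecial vertex. This gives $\CH$. The image of $\mu$ is $\sum_j\mu_j$. Replacing $L$ by an extension multiplies it by the degree, so we can make it zero. The field $F$ exists by weak approximation and Krasner's lemma.
\end{proof}

\emph{Until \S\ref{ss:end}, the triple $(\eG,X,\CG)$ is of induced type and $K^p$ is neat.} Let $\CF=\CF_{G,\mu^{-1}}$ and $\CF'=\CF_{G,\mu}$ be the flag varieties over $\breve E$, and let $d$ be their dimension. Modification of the trivial bundle gives a $G$-bundle $\CE$ on the Fargues--Fontaine curve over $\CF$, that is, a map $\CF\to\Bun_G$. A superscript ``$\bas$'' denotes the locus where $\CE$ is basic. Let $b_0\in B(G,\mu^{-1})$ be basic, and let $\Omega\subset\CF'$ be its admissible locus. The \emph{residual degree} of a rank one point over $C'$ is the transcendence degree of the residue field of its valuation ring over that of $O_{C'}$.

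\begin{lemma}\label{codim}
Every rank one point of $\CF_{C'}\setminus\CF_{C'}^\bas$ or of $\CF'_{C'}\setminus\Omega_{C'}$ has residual degree at most $d-2$.
\end{lemma}

\begin{proof}
In both flag varieties, the stratum with Newton point $\nu$ is stable under specialization and has Krull dimension $d-\langle2\rho,\nu\rangle$ \cite[Prop.~5.3]{CFS}. The closure of a point of residual degree $r$ has Krull dimension $r$. So we need $\langle2\rho,\nu\rangle\ge2$ for non-central $\nu$.

We compute in the split adjoint group over $L$. Let $M$ be the centralizer of $\nu$. The Kottwitz invariant vanishes, so $\nu$ is the projection to the center of $M$ of an element of the coroot lattice. Hence, for each simple root $\alpha$ outside $M$, the pairing of $\nu$ with the fundamental weight $\omega_\alpha$ is an integer $\ge0$, and these integers are not all zero. Finally, $2\rho-2\rho_M=\sum_\alpha n_\alpha\omega_\alpha$, summed over the same $\alpha$, with $n_\alpha=2-\langle2\rho_M,\alpha^\vee\rangle\ge2$.
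\end{proof}

\subsection{The Hodge--Tate period map}\label{ss:HT}

Write $\Sh\subset\Sh^*$ for the varieties of level $\eK$ over $\breve E$. Choose a smooth toroidal compactification $\Sh^\tor$. Let $\CX=\varprojlim_{K'}\Sh^*_{K'K^p}$, and let $\CX^\tor$ be the limit of the normalizations of $\Sh^\tor$ in the $\Sh_{K'K^p}$. Let $\CP$ be the canonical extension of the standard principal bundle to $\Sh^\tor$, with its logarithmic connection and its Hodge flag. We use the following facts.
\begin{itemize}
\item[(P1)] The Hodge--Tate period map extends to $\pi\colon\CX^\tor\to\CF$. The fiber of $\pi^*\CE$ at the leg, with the flag that defines the inverse modification, is $K$-equivariantly the pull-back of $\CP$ with its Hodge flag (\cite[Thm.~5.3.1]{DLLZ}, \cite[\S4.4]{BP}, \cite[\S4.2]{RC}).
\item[(P2)] The logarithmic Kodaira--Spencer map of $\CP$ is an isomorphism. Each stratum of $\Sh^\tor$ is smooth over a stratum of $\Sh^*$. The transition maps induce finite \'etale maps between the strata of the minimal compactifications \cite{Pi}.
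\item[(P3)] Let $U$ be a smooth rigid space over a finite extension $E'$ of $\breve E$, with a map $U\to\Sh$. If $\CE|_U$ is pulled back from $\Spd E'$, then the induced constant structure on $\CP|_U$ is horizontal. Indeed, a connection is determined by its $\mathbb B^+_{\rm dR}$-local system \cite[Thm.~7.2]{Sc}, which here is the completion of $\CE$ at the leg.
\end{itemize}

Choose a rational representation $V_0$ of $\eG_0$ and an $O_L$-lattice $\Lambda_0\subset V_0\otimes L$ such that $\CH\to\GL(\Lambda_0)$ is a closed immersion. Regard $\Lambda=\Lambda_0\oplus\Lambda_0^\vee$ as a representation of $\CG$ over $\Z_p$. Fix $n_0$ such that the weights of $\mu$ on $\Lambda$ lie in $[-n_0,n_0]$. A point of $\CF$ defines a lattice $\Xi\subset\Lambda\otimes B_{\rm dR}$. The determinant of $(\Lambda\otimes B^+_{\rm dR})/\xi^{n_0}\Xi$ is an ample equivariant line bundle on $\CF_C$. By (P1), its pull-back is the canonical extension of the Griffiths bundle. On each $\Q$-simple factor, the latter is a positive rational multiple of the logarithmic canonical bundle. So a very ample power $\CL$ pulls back to a very ample line bundle $\omega$ coming from $\Sh^*$. Let $s_0,\dots,s_N$ be a basis of $H^0(\CF_C,\CL)$, and put
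\[
\mathrm{Cone}=\varprojlim\nolimits_{K'}\Big(\Spec\bigoplus\nolimits_{n\ge0}H^0(\Sh^*_{K'K^p,C},\omega^n)\Big)^\diamondsuit .
\]

\begin{lemma}\label{HT}
{\rm(i)} The map $\pi$ factors through a proper $G(\Q_p)$-equivariant map $\pi\colon\CX\to\CF$, and the $s_i$ define functions on $\mathrm{Cone}$. For $y\colon S\to\CF_C$ with a trivialization of $y^*\CL$, the space $\CX_S=\CX\times_\CF S$ is the closed subspace of $S\times_C\mathrm{Cone}$ where $s_i=s_i(y)$ for all $i$.

{\rm(ii)} The locus $\CX^\bas$ does not meet the boundary.
\end{lemma}

\begin{proof}
(i) A geometric fiber of $\CX^\tor\to\CX$ is a limit of connected proper varieties on which $\omega$ is trivial. So the $s_i$ are constant on it, and they descend to $\CX$. They give functions on the total space of $\omega^{-1}$ which vanish on the zero section, and these descend to $\mathrm{Cone}$. Equivariance holds on the dense interior. The last assertion is then clear.

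(ii) A boundary point of $\CX^\tor$ is fixed by a non-trivial element of its inertia group in $K$. This gives a non-trivial automorphism of $\CE$, which is trivial on the fiber at the leg by (P1). But $\Aut(\CE_{b_0})=J_{b_0}(\Q_p)$ acts faithfully on each fiber.
\end{proof}

\subsection{A Hartogs theorem}\label{ss:Hartogs}

For $C'\supset C$, let $X^+=\varprojlim_mX_m$ be the absolute integral closure of $\Sh^*_{C'}$, taken component by component. Here $X_m$ runs through the finite normal covers. We fix a map $X^+\to\CX$ over $\Sh^*$.

\begin{lemma}\label{approx}
The map $\pi\colon X^+\to\CF\subset\BP^N$ is a uniform limit of finite morphisms $\pi_m\colon X_m\to\BP^N$.
\end{lemma}

\begin{proof}
Choose a projective model on which $\omega$ extends to an ample bundle, and compatible $p$-power roots of this bundle on the absolute integral closure of the model. Consider the section ring, graded by $\Z[1/p]_{\ge0}$. It is integrally closed, and its homogeneous elements have $p$-th roots. So its $p$-adic completion is perfectoid. The associated adic space is the unit disc in the cone over $X^+$. As in Lemma \ref{HT}, $s_i$ is a function on this space, and it is homogeneous of degree one. It is therefore a uniform limit of sections of $\omega$ on the $X_m$. Close approximations to $s_0,\dots,s_N$ generate the ample bundle $\omega$, so they define a finite morphism.
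\end{proof}

\begin{proposition}\label{Hartogs}
Let $S$ be a diamond over $C$, let $V\subset\CF_C\times_CS$ be an open subspace which is quasi-compact over $S$, and let $\tilde V\to V$ be pro-finite-\'etale. Let $\CO^\sharp$ be the structure sheaf for an arbitrary untilt $S\to\Spd\Q_p$. Then restriction
\[
\CO^\sharp(\CX_{\tilde V})\to\CO^\sharp(\CX^\bas_{\tilde V})
\]
is bijective.
\end{proposition}

\begin{proof}
By $v$-descent, we may assume that $S=\Spa(R,R^+)$ is strictly totally disconnected. Let $\mathfrak P$ be an admissible blow-up of $\BP^N_{R^+}$ on which $V$ is defined. The non-basic locus specializes onto a closed subset of the special fiber of $\mathfrak P$. By Lemma \ref{codim}, this subset has relative dimension $\le d-2$. It is therefore an intersection of constructible closed sets $Z$ of relative dimension $\le d-2$. As $\mathfrak P$ and $Z$ vary, the quasi-compact opens $V_Z=V\setminus{\rm sp}^{-1}(Z)$ exhaust $V^\bas$.

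Let $\varpi$ be a pseudo-uniformizer of $C^\flat$ which divides $p$ in both untilts. By d\'evissage, it is enough to show that the fiber of
\begin{equation}\label{loccoh}
R\Gamma(\CX_{\tilde V},\CO^+/\varpi)\to R\Gamma(\CX_{\tilde V}|_{V_Z},\CO^+/\varpi)
\end{equation}
is almost zero in degrees $\le1$. This can be tested on the stalks over $\pi_0(S)$, and it depends only on rank one points. So let $S=\Spa(C',O_{C'})$.

First replace $\CX$ by $X^+$. For $\pi_m$ close to $\pi$, the two maps have the same specialization in $\mathfrak P$. Thus $X_m$ has a model which is finite over $\mathfrak P$, and the preimage of $Z$ in it has dimension $\le d-2$. The preimage in $X^+$ of an affine open of $\mathfrak P$ is affinoid perfectoid. Its ring of integers is the completed absolute integral closure $R_0^+$ of an affine open $\Spec R_0$ of this model.

We claim that $H^i_Z(R_0^+/p)=0$ for $i\le1$. Descend $R_0$ and $Z$ to finitely generated $\Z_p$-subalgebras of $O_{C'}$, keeping flatness and the bound on the fiber dimension of $Z$. This writes $R_0^+$ as a filtered colimit of absolute integral closures $R_1^+$ of excellent domains $R_1$ in which $Z$ has codimension $\ge3$. By Bhatt's theorem \cite{Bh}, $R_1^+/p$ is Cohen--Macaulay over $R_1/p$. The claim follows.

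By almost purity, a pro-finite-\'etale cover of an affinoid perfectoid space is almost flat. So the assertion about \eqref{loccoh} holds with $X^+$ in place of $\CX$, and also with $X^+\times K$. Let $q\colon X^+\times K\to\CX$ be the natural cover and $\Gamma=\Gal(X^+/\Sh^*)$. Then $\CO^+/\varpi=(q_*\CO^+/\varpi)^\Gamma$, as one sees on stalks. Hence the quotient $(q_*\CO^+/\varpi)/(\CO^+/\varpi)$ embeds in a product of copies of $q_*\CO^+/\varpi$, and almost has no sections supported over $Z$. The long exact sequence gives the assertion for $\CX$.
\end{proof}

\section{\texorpdfstring{Descent to $\Bun_G$}{Descent to BunG}}

\subsection{The basic locus}

Let $J=J_{b_0}(\Q_p)$. Let $\CM_\infty$ be the basic local Shimura variety at infinite level. It is a $J$-torsor over $\CF^\bas$ and a $G(\Q_p)$-torsor over $\Omega$. Put
\[
Y=(\CX\times_\CF\CM_\infty)/G(\Q_p),\qquad \BJ=(\CX\times_\CF\CM_\infty)/K .
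\]
The period map $Y\to\Omega$ is proper and $J$-equivariant. The map $\BJ\to Y$ is \'etale and surjective. By Lemma \ref{HT}(ii), $\BJ$ is a $J$-torsor over the open subspace $\Sh^\bas$ of $\Sh$.

\begin{theorem}\label{basic}
There is a profinite set $I$ with an action of $J$ such that $Y\simeq I\times\Omega$, equivariantly and over $\breve E$.
\end{theorem}

\begin{proof}
\emph{Step 1: parallel transport} (compare \cite{Sh}). Let $J_0\subset J$ be compact, open and torsion-free. Put $U=\BJ/J_0$; this is a smooth rigid space. At a classical point of $U$, the Galois group is an inertia group, and it acts through $J_0$. This representation is $C$-admissible, because the fiber of $\CE$ at the leg comes from $\CP$. By Sen's theorem \cite{Se} it has finite image, so it is trivial.

Now take a closed polydisc in $U$ over a finite extension $E'$ of $\breve E$. Each finite quotient of $\BJ\to U$ gives a cover of $\Spec O_{E'}[\![t_1,\dots,t_d]\!][1/p]$ in which all closed points split. A cover of a dense open of a regular excellent scheme which is unramified along every curve is unramified \cite[Prop.~4.1]{KS}. So the cover splits over the open polydisc.

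Locally on $U$, let $N\subset U\times_{\breve E}U$ be a small tubular neighborhood of the diagonal. The formal isomorphism $p_1^*\BJ\simeq p_2^*\BJ$ along the diagonal converges on $N$, since we have just bounded its Taylor coefficients at all classical points. We call it \emph{parallel transport}. It commutes with $J$ and with \'etale pull-back. It moves the Hodge flag at the second point into the flag variety of $\CP$ at the first point. By (P3) and (P2), this identifies a neighborhood of the diagonal with a neighborhood of the Hodge section.

Let $G_\epsilon\subset G_C$ be small affinoid subgroups, isomorphic to polydiscs. Let $D\subset\Omega_C$ be a quasi-compact open. Then $Y_D$ is quasi-compact. By the above, for small $\epsilon$, parallel transport lifts the action of $G_\epsilon$ on $D$ to an action $\star$ on $Y_D$. For $j\in J\cap G_\epsilon$ we have $j(g\star x)=(jgj^{-1})\star(jx)$.

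\emph{Step 2: $Y_D\to D$ is pro-finite-\'etale.} For a small compact open $J_1\subset J\cap G_\epsilon$, the formula $j*x=j(j^{-1}\star x)$ defines an action of $J_1$ on $Y_D$ over $D$. Two nearby points of $\BJ$ differ by parallel transport followed by a unique small $j\in J$. They have the same period exactly when the transport is the one given by $j^{-1}$. Hence, for $J_1$ small, $J_1\times Y_D\to Y_D\times_DY_D$ is an open immersion. So $Y_D/J_1\to D$ is proper with open diagonal, and $Y_D=\varprojlim Y_D/J_1$.

It remains to see that $Y_D/J_1$ is \'etale over $D$. Cover $Y_D$ by affinoid perfectoid spaces $T=\varprojlim T_n$, with $T_n$ \'etale over $U_C$. Approximate the period map of $T$ by a map $f\colon T_n\to D$, so that the two differ by some $g_0\in G_\epsilon(T)$. The map $G_\epsilon\times_CT\to Y_D/J_1$, $(g,t)\mapsto gg_0\star t$, lies over $(g,t)\mapsto gf(t)$. Since the diagonal is open, it factors through $G_\epsilon\times_CT_{n'}$ for some $n'$. This space is smooth over $D$. So $Y_D/J_1\to D$ has \'etale local sections through every point. It is therefore \'etale, hence finite \'etale.

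\emph{Step 3: $Y_C$ is constant.} Write $\CF'=G\cdot o$. Let $e_1,\dots,e_d$ be root vectors spanning the abelian nilpotent algebra opposite to $o$. For $g\in G$ and $t=\sum t_ie_i$, the points $go$ and $g\exp(t)o$ are joined by a chain of $d$ projective lines. These are the closures of the curves
\[
s\mapsto g\exp(t_1e_1+\dots+t_{i-1}e_{i-1}+se_i)\,o .
\]
Suppose that $(g,t)$ has maximal residual degree over some $C'$. The maps $G\times\BP^1\to\CF'$ which sweep out the lines are smooth. So each point of the chain has residual degree $\ge d-1$, and the chain lies in $\Omega$ by Lemma \ref{codim}. Since $\BP^1$ is simply connected, Step 2 gives an isomorphism between the fibers of $Y$ at the two ends of the chain, over the partially proper open set where the chain lies in $\Omega$.

Fix $g_0\in G(C)$ with $g_0o\in D$, and let $I$ be the fiber of $Y$ at $g_0o$. For $(z,g,g')$ in $D\times_CG_\epsilon g_0\times_CG_\epsilon$, define $t$ by $g\exp(t)o=g'z$, whenever this is possible. Using $\star$, we obtain an isomorphism $Y_z\simeq I$ over a partially proper open subset of this product. For each rank one point $z$, this subset contains the Gauss point of the polydisc $G_\epsilon g_0\times_CG_\epsilon$ over $z$. These Gauss points vary continuously with $z$ in the Berkovich topology. We get a continuous map $|Y_D|\to I$ which is bijective on each geometric fiber. Thus $Y_D\simeq I\times D$. As $\Omega_C$ is connected \cite{GL}, it is exhausted by connected $D$. Hence $Y_C=I\times\Omega_C$ with $I=\pi_0(Y_C)$. The action $*$ is the action of $J$ on $I$, so the $J$-orbits in $I$ are open.

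\emph{Step 4: $\Gal(C/\breve E)$ acts trivially on $I$.} Let $I'$ be the set of fixed points in $\varprojlim_{K^p}I$. It is stable under $J\times\eG(\BA_f^p)$. So it comes from an open and closed subset of $I$, and defines a $\eG(\BA_f)$-invariant idempotent on $\CX_C^\bas$. By Proposition \ref{Hartogs}, the idempotent extends to $\CX_C$. Since $\eG(\BA_f)$ permutes the components of the Shimura tower transitively, it suffices to show that $I'$ is not empty.

By weak approximation for maximal tori, choose $T\subset\eG$ with the following properties. Some $h\in X$ factors through $T_{\mathbb R}$. The torus $T_{\Q_p}$ is induced from an unramified elliptic torus of $\eG_{0,L}$. Every conjugacy class of the Weyl group occurs as the Frobenius at some prime which is totally split in a splitting field of $\eG$. By the last condition, the Galois group of the reflex field is transitive on the Weyl orbit of $\mu_h$. By the second, $T$ lies in a Borel subgroup over $\breve\Q_p$, so the dominant member $\mu_T$ of this orbit is defined over $\breve E$.

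Take the Galois conjugate of the special point $[h,1]$ whose reciprocity law is that of $(T,\mu_T)$. The group $\Gal(C/\breve E)$ acts on this point through a crystalline representation with values in $T(\Q_p)$. The Newton point is central, because $T_{\Q_p}$ is elliptic. So the point is basic and has a Galois invariant framing. It defines an element of $I'$.
\end{proof}

\subsection{Extension of the descent datum}

\begin{theorem}\label{descent}
There is a $v$-stack $\CI\to\Bun_G$, covered by $\CX$, with $\CX=\CI\times_{\Bun_G}\CF$, compatibly with $G(\Q_p)$ and with the prime-to-$p$ Hecke maps. The interior of $\CX$ is the preimage of an open substack $\CI^\circ$.
\end{theorem}

\begin{proof}
Let $\CR=\CF\times_{\Bun_G}\CF$; the two factors may have different legs. We need a descent datum $p_1^*\CX\simeq p_2^*\CX$ over $\CR$. By Theorem \ref{basic}, $\CX^\bas$ is the pull-back of $[I/J]\to[*/J]\subset\Bun_G$. This gives the datum over $\CR^\bas$.

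Let $r=(y_1,y_2,\alpha)\in\CR(S)$, where $S$ is strictly totally disconnected. Lift both legs to $C$. We deform $r$, keeping the legs fixed. Let $V_1$ be a small ball over $S$ around $y_1$. Over a perfectoid pro-finite-\'etale cover of $V_1$, and after shrinking $V_1$, we can trivialize the fiber of $\CE$ at the second leg. The pair $(y_2,\alpha)$ determines a flag in this fiber over $y_1$. Let $V_2$ be a small ball around that flag. The modifications defined by the points of $V_2$ are geometrically trivial, and their trivializations form a $G(\Q_p)$-torsor. After shrinking again, this torsor reduces to a compact open subgroup. We obtain a pro-finite-\'etale cover $\tilde V\to V_1\times_SV_2$, a section $S\to\tilde V$, and a map $\tilde V\to\CR$ which extends $r$. Its first projection is the tautological map to $V_1\subset\CF$.

Trivialize $p_2^*\CL$ on $\tilde V$. The automorphic forms of all levels $K'K^p$ then become functions on $(p_2^*\CX)_{\tilde V}$, for the second untilt. Transport them to $(p_1^*\CX)^\bas_{\tilde V}$. By Proposition \ref{Hartogs}, applied over the base $V_2$, they extend uniquely to $(p_1^*\CX)_{\tilde V}$. We get a map $(p_1^*\CX)_{\tilde V}\to\mathrm{Cone}$. It satisfies the equations of Lemma \ref{HT}(i) on the basic locus, hence everywhere. So it is a map $(p_1^*\CX)_{\tilde V}\to(p_2^*\CX)_{\tilde V}$, and it is the only one which extends the basic datum.

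Restrict this map to $S$. Near $S$, two deformations as above are dominated by a third, namely a piece of their fiber product over $S$ and $\CR$. By uniqueness, the restriction is independent of all choices, and is therefore functorial in $S$. We obtain a map $p_1^*\CX\to p_2^*\CX$ over $\CR$ which extends the basic datum. A point of $\CF\times_{\Bun_G}\CF\times_{\Bun_G}\CF$ can be deformed in the same way. So the cocycle condition follows from uniqueness, and so do the compatibilities with $G(\Q_p)$ and $\eG(\BA_f^p)$.

Finally, a point of $\CX$ is interior if and only if $K^p$ acts freely on its fiber in the prime-to-$p$ tower. The descent datum preserves this condition.
\end{proof}

\subsection{Isogenies}

For a point $x\in[\CX/K](T)$, let $\CM_x\to T$ be the space of points of $[\CF/K]$ with the same leg as $x$, together with an identification of their $G$-bundle with $\CE_x$. It is \'etale and partially proper over the flag bundle of the fiber of $\CE_x$ at the leg. It has a base point, given by $x$. Theorem \ref{descent} gives a map $u\colon\CM_x\to[\CX/K]$.

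\begin{lemma}\label{etale}
If $x$ is interior, then $\CM_x\to T\times_{\Spd\breve E}\Sh$ is \'etale.
\end{lemma}

\begin{proof}
We may take $T=\Sh$. Both sides are then smooth rigid spaces of relative dimension $d$, so we can work over a classical point $x$. There $u^*\CE$ is constant. By (P3), $u^*\CP$ is the constant connection with the tautological flag. Its Kodaira--Spencer map is an isomorphism and factors through $du$. So $du$ is injective.
\end{proof}

At the boundary we have the following substitute.

\begin{lemma}\label{boundary}
Let $T$ be a product of rank one geometric points over $C$. Let $x\in[\CX/K](T)$ lie over a stratum $\Sigma$ of $\Sh^*$. Then the base point has an open neighborhood $\BB\subset\CM_x$ such that $u(\BB)$ lies over $\Sigma$ and the following holds. If $x'\in[\CX/K](T)$ lies over $\Sigma$, then every lift of $x'$ to $\BB$ at a point $t\in T$ extends to a neighborhood of $t$.
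\end{lemma}

\begin{proof}
Lift $x$ to $\CX^\tor$. Consider the flag bundle of $\CP$ over $\CX^\tor$, and an open tubular neighborhood $\BB$ of the Hodge section of small radius. By (P1) and quasi-compactness, $\BB$ lifts to a neighborhood of the base point in $\CM$.

Parallel transport for the logarithmic connection of $\CP$ converges on a small neighborhood of the logarithmic diagonal of $\Sh^\tor$. By (P2), it identifies this neighborhood with a neighborhood of the Hodge section. Composing the inverse with the second projection gives a map $v\colon\BB\to\Sh^\tor$. Each fiber of $\BB$ maps smoothly, under $v$, to the toroidal stratum through its center.

Over a classical interior point, $u$ and $v$ both invert the period map, by the proof of Lemma \ref{etale}. So they agree on that fiber of $\BB$, which is connected. By density, they induce the same map to $\Sh^*$ everywhere. It follows from (P2) that over $T$ we have a smooth map $\BB\to T\times_C\Sigma$. Hence the given lift extends, near $t$, to a section $z$ of $\BB$ such that $u(z)$ and $x'$ have the same image in $\Sigma$. By (P2) again, the isomorphisms between $u(z)$ and $x'$ in $[\CX/K]$ form a countable tower of surjective finite \'etale covers. Such a tower has a section through any given point.
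\end{proof}

\section{The special fiber}

Let $\Sht\to\Spd O_{\breve E}$ be the stack of $\CG$-shtukas bounded by $\mu$. Its generic fiber is $[\CF/K]$ \cite[\S2.5]{PR}. Put
\[
\CS=\CI\times_{\Bun_G}\Sht,\qquad \CY(R)=\CS(\Spd R)\quad\text{for a perfect $k$-algebra $R$}.
\]
The generic fiber of $\CS$ is $[\CX/K]$. By \cite[Thm.~2.3.8]{PR}, a shtuka over $\Spd R$ is a $\CG$-torsor over $W(R)$ with a meromorphic Frobenius.

\subsection{Charts for shtukas}\label{ss:charts}

Let $\pi_L$ be a uniformizer of $L$. Let $F_1\subset C$ be the completion of $\breve L(\pi_L^{1/p^\infty})$, so that $F_1^\flat=k(\!(t^{1/p^\infty})\!)$. The $j$-th embedding of $L$ gives a surjection $W(O_{F_1}^\flat)\otimes_{\Z_p}O_L\to O_{F_1}$. Choose generators $\xi_j$ of the kernels such that $\xi=\prod\xi_j$ lies in $W(O_{F_1}^\flat)$, and such that $\xi_j$ is congruent modulo $[t]$ to an element $\bar\xi_j$ of $W(k)\otimes O_L$. Put $m_j=\mu_j(\xi_j)^{-1}$ and $H=(L^+\CG)^e=\Spec B$. For $h\in H(R^+)$ and a leg over $O_{F_1}$, put
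\[
a_j(h)=h_1m_1\cdots h_jm_j,\qquad a(h)=a_e(h)\in G(W(R^+)[1/\xi]).
\]
Define $\bar a(h)$ in the same way, using the $\bar\xi_j$. An isomorphism from the shtuka with Frobenius $a$ to the one with Frobenius $a'$ is an element $g$ with $a'=ga\phi(g)^{-1}$. We record four properties.

(C1) \emph{The element $a(h)$ is bounded by $\mu$. Over a product of geometric points, every $a\in G(W(R^+)[1/\xi])$ bounded by $\mu$ is isomorphic to some $a(h)$.} Indeed, the chains of cosets of the $a_j(h)$ form an iterated flag bundle. It is proper and topologically flat, so it maps onto the $v$-sheaf local model. Flags over a strictly henselian valuation ring lift to the group. Thus $a=a(h)h'$ with $h'$ integral, and $\phi$-conjugation removes $h'$. The same argument applies to $\bar a$ over $\kappa$.

(C2) \emph{The map $H^\sd\times\Spd O_{F_1}\to\Sht\to\Bun_G$ defined by $a$ is isomorphic to the pull-back of the map $H^\sd\to\Bun_G$ defined by $\bar a$.} Indeed, $a\equiv\bar a$ modulo $[t]$, and the identity lifts uniquely to an isomorphism near infinity, as in \cite[\S3.4]{PR}.

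(C3) Let $\CD(R^+)$ be the group of $(g_1,\dots,g_e)\in\CG(W(R^+))^e$ such that each $m_jg_jm_j^{-1}$ is integral. Since $\mu_j$ is minuscule, the condition says that $g_j$ lies in a parabolic subgroup modulo $\xi_j$. Put $g_0=\phi^{-1}(g_e)$. Then $\CD$ acts on $H$ by
\[
h'_j=g_{j-1}h_j(m_jg_jm_j^{-1})^{-1},
\]
and $g_0$ is an isomorphism from $a(h)$ to $a(h')$. Using the $\bar\xi_j$, we get a perfect group scheme $\bar\CD$. It is an extension of a reductive group by a pro-unipotent group.

(C4) Let $M=\Lambda\otimes W(R^+)$. The lattices $(\xi_1\cdots\xi_j)^{n_0}a_j(h)M$ filter $M/\xi^{n_0}a(h)M$. Each step is isomorphic to $M/\xi_j^{n_0}m_jM$, which is a successive extension of free modules over the untilt of $R^+$. The product of their determinants is a trivialized line bundle $\lambda$ on the chart, on which $\CD$ acts through a character with values in the units. On the generic fiber, a power of $\lambda$ is $\CL$. In characteristic $p$, it is the determinant $\det(M/p^{n_0}\bar aM)$ of Bhatt and Scholze \cite{BS}, which depends only on the shtuka.

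\subsection{An affine chart}

Let $\CW=\CI\times_{\Bun_G}H^\sd$. This is a $v$-sheaf, proper over $H^\sd$. By (C2), $\CW\times\Spd C$ is the pull-back of $[\CX/K]\to[\CF/K]$ to $H^\sd\times\Spd C$.

\begin{proposition}\label{affine}
There is a perfect $B$-algebra $A$ such that
\[
\CW(R,R^+)=\{A\to R^\circ\ \text{mapping $B$ into $R^+$}\}.
\]
\end{proposition}

\begin{proof}
Let $A$ be the ring of functions on $\CW$. The space $\CW\times\Spd\breve\Q_p$ is quasi-compact, so every untilted function $f$ on it is bounded. Suppose $|f|\le1$. For a map $T=\Spa(R,R^+)\to\CW$, the pull-back of $f$ is bounded by $1$ on the whole of $T\times\Spd\breve\Q_p=\Spa W(R^+)\setminus\{p[\varpi]=0\}$. It therefore lies in $W(R^\circ)$ \cite[\S5.2]{KL}. Its Witt components are functorial in $T$, so they are elements of $A$. Applied to Teichm\"uller lifts, the same boundedness shows that all elements of $A$ are power-bounded. Thus the ring of functions on $\CW\times\Spd\breve\Q_p$ is $W(A)[1/p]$.

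Let $\CW'$ be the functor in the statement. There is a natural map $\CW\to\CW'$. Let $F_\infty$ be the completion of $\breve\Q_p(p^{1/p^\infty})$. Expanding in fractional powers of $p$, we see that $\CW\times\Spd F_\infty$ and $\CW'\times\Spd F_\infty$ have the same ring of functions, namely $W(A)\hot F_\infty$.

Let $S$ be the $K$-torsor over $H^\sd\times\Spd C$ defined by $\CF\to[\CF/K]$. It is a countable limit of finite \'etale covers of $H^\sd\times\Spd F_\infty$. By almost purity, $\CO(S)$ is a direct summand of an orthonormalizable Banach module, so forming rings of functions commutes with base change to $S$. Hence $\CO(\CW'_S)=\CO(\CW_S)$.

Now $\CW_S=\CX_S$, and $\CL$ is trivial on $S$ by (C4). So the automorphic forms define a map $\CW'_S\to\mathrm{Cone}$. It satisfies the equations of Lemma \ref{HT}(i), since it does so on $\CW_S$. We get a retraction $\CW'_S\to\CW_S$. The composite $\CW'_S\to\CW_S\to\CW'_S$ is the identity on functions, so it is the identity.
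\end{proof}

Put $\bW=\Spec A$. Let $R^+$ be a discrete perfect ring, or a ring of integral elements in a perfectoid ring. The ring of functions on $\Spd R^+$ is $R^+$ (compare \cite[Prop.~18.3.1]{SW}). Hence
\begin{equation}\label{Spd}
\Hom(\Spd R^+,\CW)=\bW(R^+).
\end{equation}
In particular, points of $\bW(R)$ define objects of $\CY(R)$, and by (C1) every object of $\CY(\kappa)$ arises in this way. An isomorphism from $\bar a(h)$ to $\bar a(h')$ carries points of $\bW$ over $h$ to points over $h'$. So $\bar\CD$ acts on $\bW$, and $\Iso=\bW\times_\CY\bW$ is a closed subscheme of $\bW\times\bW\times L^+\CG$.

The shtuka of a rank one point $x\in[\CX/K](C')$ extends uniquely to a Breuil--Kisin--Fargues module \cite[Prop.~2.4.6]{PR}. By (C1) and \eqref{Spd}, $x$ comes from a point of $\bW(O_{C'}^\flat)$, and extends canonically to a map $\Spd O_{C'}\to\CS$. We call the restriction of this map to the residue field the \emph{reduction} of $x$ in $\CY$. It does not depend on the choices made in \S\ref{ss:charts}.

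\subsection{Separatedness}

An isomorphism of shtukas over the fraction field of a perfect valuation ring need not be integral. The next theorem says that it is, if it comes from an isomorphism in $\CY$.

\begin{theorem}\label{sep}
The morphism $\Iso\to\bW\times\bW$ is integral.
\end{theorem}

\begin{proof}
The morphism is affine, so we check the valuative criterion. Let $V$ be a valuation ring with algebraically closed fraction field $\kappa$. Let $w_1,w_2\in\bW(V)$, and let $g\in\CG(W(\kappa))$ be an isomorphism between them in $\CY(\kappa)$. We must show that $g\in\CG(W(V))$. It is enough to show that $g\in G(W(V)[1/p])$.

If both isocrystals have constant Newton point on $\Spec V$, then both are constant \cite[Thm.~I.2.1]{FS}, and every isomorphism over $\kappa$ extends. In general the Newton strata are constructible. So there are finitely many jumps, each between two adjacent primes. Passing successively to localizations and quotients of $V$, we reduce to the case that $V$ has rank one.

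Choose $\varpi\ne0$ in the maximal ideal of $V$. Let $D=\Spd V\times\Spd C$, where $V$ is discrete. Let $D_n\subset D$ be the annulus $|\varpi|\ge|p|^{1/n}$, and let $\eta=\Spd\kappa\times\Spd C$ be the point where $|\varpi|=1$. The map $\varinjlim\CO(D_n)\to\CO(\eta)$ is injective with dense image. The $w_i$ define maps $x_i\colon D\to[\CX/K]$, whose $G$-bundles $\CE_i$ come from the two isocrystals over $V$. The isomorphism $g$ identifies $\CM_{x_1}$ and $\CM_{x_2}$ over $\eta$, compatibly with $u$.

Choose rank one geometric points $t_n$ of $D$ with $|\varpi|=|p|^{1/n}$. Let $T=\Spa(R,R^\circ)\to D$ be their product. Let $t_\infty=\Spa(C_\infty,C_\infty^+)$ be a connected component of $T$ given by a non-principal ultrafilter. Its rank one point maps to $\eta$, and $C_\infty^{\flat+}\cap\kappa=V$.

Let $\Sigma$ be the stratum containing $x_1(\eta)$. The equations of the closure of $\Sigma$ vanish at $\eta$, hence on $D$. So $x_1(t_n)\in\Sigma$ for large $n$. Discard the other $t_n$, and let $\BB\subset\CM_{x_1}$ be the neighborhood over $T$ given by Lemma \ref{boundary}.

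The space $\CM_{x_2}$ is \'etale and partially proper over a flag bundle. By the density noted above, it has a section $z$ over some $D_n$ such that $z(\eta)$ is arbitrarily close to the base point of $\CM_{x_1}$. Choose $z$ with $z(t_\infty)\in\BB$, and put $x'=u(z)$. Then $x'(\eta)$ lies over $\Sigma$. As before, $x'(t_n)$ lies over $\Sigma$ for large $n$. By Lemma \ref{boundary}, the lift $z(t_\infty)$ of $x'$ extends to a section of $\BB$ on an open and closed neighborhood of $t_\infty$. On this neighborhood we obtain an isomorphism $\CE_1\simeq\CE_{x'}\simeq\CE_2$, and it equals $g$ at $t_\infty$.

Since the ring of integral elements of $T$ is $R^\circ$, this isomorphism extends across the divisor at infinity \cite[Prop.~2.1.3]{PR}. Restrict it to that divisor and to $t_\infty$. We find that $g$ has coefficients in $W(C_\infty^{\flat+}/\mathfrak m)[1/p]$, where $\mathfrak m$ is the ideal of topologically nilpotent elements. Since $C_\infty^{\flat+}\cap\kappa=V$, we get $g\in\CG(W(V))$.
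\end{proof}

\begin{corollary}\label{torsor}
The map $\bW^\sd\times\Spd F_1\to[\CX_{F_1}/K]$ is a torsor under $\CD$.
\end{corollary}

\begin{proof}
We may work over $C$. The map is quasi-compact. So its image in $|\Sh^*_C|$ is pro-constructible, and it contains all classical points. These are dense in the constructible topology, so the map is a $v$-cover.

Take two $(R,R^+)$-points, over $h$ and $h'$, and an isomorphism between their images. By \cite[Prop.~2.2.7]{PR}, it is given by some $g_0\in\CG(W(R^\circ))$. At each geometric point, the reduction of $g_0$ is a point of $\Iso$, and it is integral by Theorem \ref{sep}. So $g_0\in\CG(W(R^+))$.

Put $g_j=a_j(h')^{-1}g_0a_j(h)$; then $g_e=\phi(g_0)$. After inverting $p$, the divisors of the $\xi_j$ are disjoint. So $g_j$ has no pole along $\xi_j$ there. If $g_{j-1}$ is integral, it follows that $h_j'^{-1}g_{j-1}h_j=m_jg_jm_j^{-1}$ lies, modulo $\xi_j$, in the parabolic subgroup which makes $g_j$ integral. By induction, $(g_j)\in\CD(R^+)$.
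\end{proof}

\section{Semiampleness of the Griffiths bundle}

\subsection{Reduction to a projective scheme}\label{ss:Z}

Let $X^+$ be as in \S\ref{ss:Hartogs}, with $C'=C$. The ringed space $Z_\infty=(|X^+|,\CO^+/\CO^{\circ\circ})$ is the limit of the perfections of the special fibers $Z_i$ of the normal projective $O_C$-models of the $X_m$.

Reduce the torsor of Corollary \ref{torsor} modulo $\CO^{\circ\circ}$. Its push-out to a quotient of $\bar\CD$ of finite type is \'etale locally trivial \cite[Thm.~1.5]{He}. It is then locally trivial on $|X^+|$, and so it comes from some $Z_i$. In this sense, $Z_\infty$ carries a $\bar\CD$-torsor with an equivariant map to $\bW$. We write $P$ for the $L^+\CG$-torsor underlying the resulting shtuka, and $y(z)\in\CY(\kappa)$ for the object defined by $z\in Z_\infty(\kappa)$.

In the same way, (C4) defines a lattice in $\omega$ which comes from a line bundle on a model of some $X_m$. Take its norm. We obtain a normal projective model $\mathfrak X$ of $\Sh_C^*$ with a $\Q$-line bundle $\lambda$. It extends a positive multiple of $\omega$, and its pull-back to $Z_\infty$ is the determinant in (C4). Let $Z$ be the special fiber of $\mathfrak X$. We take $\mathfrak X$ so fine that the torsor under the reductive quotient of $\bar\CD$ is defined on the special fiber of the normalization of $\mathfrak X$ in some $X_m$.

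\begin{lemma}\label{relation}
{\rm(i)} The isomorphism class of $y(z)$ depends only on the image of $z$ in $Z(\kappa)$.

{\rm(ii)} The resulting equivalence relation $\CR_Z\subset Z\times Z$ is closed.

{\rm(iii)} The bundle $\lambda$ is torsion on every equivalence class in $Z_\kappa$.
\end{lemma}

\begin{proof}
(i) By Zariski's connectedness theorem, $\Gal(X^+/\Sh^*)$ is transitive on the connected components of a geometric fiber of $Z_\infty\to Z$. It preserves the class of $y$. So consider one component $\Phi$. It is a limit of connected proper schemes. By the choice of $\mathfrak X$, each bundle on $\Phi$ associated with a representation of $\bar\CD$ is a successive extension of trivial bundles. A section which vanishes at one point therefore vanishes everywhere.

Write $A$ as the union of $\bar\CD$-stable, perfectly finitely generated subalgebras $A_i$. Apply the last remark to the ideal of an orbit closure in $\Spec A_i$. It shows that two points of $\Phi$ define orbits with the same closure, hence the same orbit. The transporters are thus non-empty affine schemes for all $i$, and so is their limit. This gives an isomorphism over an extension of $\kappa$, and then over $\kappa$ by Theorem \ref{sep}.

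(ii) The set $\CR_Z$ is the image of a closed subset of $\bW^\sd\times\bW^\sd\times\Spd C$ under specialization. So it is pro-constructible. A point of $Z$ with values in a valuation ring lifts, after extending the ring, to a higher rank point of $\Sh^*$, and then to $\bW$ by Corollary \ref{torsor}. Theorem \ref{sep} now shows that $\CR_Z$ is stable under specialization.

(iii) Let $w\in\bW(\kappa)$. The fiber of $\Iso$ over $w$ is integral over the isomorphism class of $w$ in $\bW_\kappa$, and the profinite group $\Aut(w)$ is transitive on the fibers of this map. The tautological isomorphism trivializes $\lambda$ on it, and $\Aut(w)$ acts on $\lambda$ through a finite group. So a power of $\lambda$ is trivial on the preimage of the class in $Z_\infty$, hence in some $Z_i$. We may assume that $Z_i\to Z$ is a map with connected fibers, followed by the quotient by a finite group. The norm of the trivialization then descends.
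\end{proof}

\subsection{Positivity}

Let $Z'$ be an irreducible closed subset of some $Z_i$. Choose a rank one point of $X^+$ over its generic point, whose valuation ring has residue field algebraic over $k(Z')$. Its closure $Z'_\infty\subset Z_\infty$ is the limit of the alterations of $Z'$. For curves, we normalize degrees on $Z'_\infty$ by the degree of the covering.

\begin{lemma}\label{nef}
The bundle $\lambda$ is nef. If $\CV$ is the bundle associated with $P$ and an algebraic representation of $L^+\CG$, then $\CV\otimes\lambda^c$ is nef for some $c>0$.
\end{lemma}

\begin{proof}
Let $Z'$ be a curve. Let $M$ be the bundle over $W(\CO_{Z'_\infty})$ associated with $\Lambda$, and let $\Psi$ be $p^{n_0}$ times its Frobenius. Then $p^{2n_0}M\subset\Psi M\subset M$, $\lambda=\det(M/\Psi M)$, and $\deg M/p=0$. Let $\delta$ be the supremum of the degrees of subbundles of $M/p$. It is finite and $\ge0$.

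Let $M'\subset M$ be a sublattice containing $p^sM$. The $p$-adic filtration of $M/M'$ at the generic point extends over the curve, by properness, to a filtration with $s$ locally free graded pieces. Each piece receives a generically surjective map from $M/p$, so has degree $\ge-\delta$. Hence $\deg\det(M/M')\ge-s\delta$.

Given a subbundle $N\subset M/p$, let $M_N\subset M$ be its preimage, and take $M'=\Psi^rM_N$. Determinants are additive, and Frobenius pull-back multiplies degrees by $p$. We obtain
\[
\frac{p^r-1}{p-1}\deg\lambda-p^r\deg N\ \ge\ -(2rn_0+1)\,\delta .
\]
Letting $r\to\infty$ gives $\deg N\le\deg\lambda/(p-1)$. For $N=0$, this says that $\lambda$ is nef. In general, it shows that $(M/p)\otimes\lambda$ is nef.

The reductive quotient of $\CG_k$ acts faithfully on the self-dual quotient $(\Lambda/\pi_L)\otimes k$ of $\Lambda\otimes k$. A closed reductive subgroup of $\GL_n$ is observable. So every irreducible representation of $L^+\CG$ is, up to a Frobenius twist, a quotient of a tensor power of $(\Lambda/\pi_L)\otimes k$. Nefness is stable under tensor products, quotients and extensions.
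\end{proof}

\begin{lemma}\label{big}
Let $Z'\subset Z$ be irreducible and closed. Suppose that the generic point of $Z'$ is isolated in the intersection of its class with $Z'$. Then $\lambda|_{Z'}$ is big.
\end{lemma}

\begin{proof}
Let $\Delta\subset Z'$ be an ample effective divisor. The generic point $\eta$ is not equivalent to a point of $\Delta$. Otherwise its class would be defined over a field of transcendence degree $<\dim Z'$, and $\eta$ would not be isolated in it. The points of $\bW$ which are isomorphic to a point of $\Delta$ form a closed subset $\bW_\Delta$, by the argument for Lemma \ref{relation}(ii).

Restrict $P$ to $Z'_\infty$. The Frobenius of the shtuka defines a map from $P$ to $LG$. It lands in the closure $Q$ of the $L^+\CG$-double coset at $\eta$, and $Q$ is an affine scheme. The orbit map of $L^+\CG$ onto the corresponding Schubert cell has a section over the open Iwahori cell. Fix one factorization, as in (C1), of a representative of the double coset. We then get a dense open $Q^\circ\subset Q$ over which the universal element is isomorphic to $\bar a(h)$, for a morphism $h\colon Q^\circ\to H$. Hence we get a morphism $P^\circ\to\bW$ on the preimage $P^\circ$ of $Q^\circ$, compatible with the maps to $\CY$.

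Choose $f_1\in A$ which vanishes on $\bW_\Delta$, but not at the image of the generic point of $P$. Choose $f_2\in\CO(Q)$ which vanishes outside $Q^\circ$, but not at the image of that point. For large $n$, the function $f_1f_2^n$ extends to a non-zero function on $P$ which vanishes over $\Delta$. A power of it is a section of $\CO(-\Delta)$ on $P$. This section generates a finite-dimensional representation of $L^+\CG$. So, on an alteration of $Z'$, there is a non-zero map $\CV\to\CO(-\Delta)$ with $\CV$ as in Lemma \ref{nef}. Then $\lambda^c(-\Delta)$ is pseudo-effective, and $\lambda$ is big.
\end{proof}

In particular, a curve in $Z$ has degree zero for $\lambda$ if and only if it lies in one class.

\begin{theorem}\label{semiample}
The bundle $\lambda$ is semiample on $Z$. The fibers of the associated contraction are the connected components of the classes.
\end{theorem}

\begin{proof}
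We use three results in characteristic $p$. A nef line bundle is semiample if it is so on the union of the subvarieties on which it is not big \cite[Thm.~1.9]{Ke}. A line bundle is semiample relative to a projective morphism if it is so on all fibers \cite[Thm.~1.1]{CT}. The quotient by a finite set-theoretic equivalence relation exists as an algebraic space \cite[Thm.~6]{Ko2}.

We show that $\lambda$ is semiample on each closed reduced $Z'\subset Z$, by induction on $\dim Z'$. First let $Z'$ be irreducible, with normalization $Z'^\nu$. If Lemma \ref{big} applies, then $\lambda$ is semiample on $Z'^\nu$ by \cite{Ke} and induction.

Otherwise, the classes define a rational map from $Z'$ to a Hilbert scheme, with positive-dimensional fibers. After flattening, normalization and Stein factorization, we get a modification $Z''\to Z'$ and an equidimensional morphism $Z''\to\Theta$ of normal projective varieties. Each fiber is connected and maps into one class, and $\dim\Theta<\dim Z'$. By Lemma \ref{relation}(iii) and \cite{CT}, $\lambda$ comes from a $\Q$-line bundle on $\Theta$. By induction, this bundle is semiample on a multisection, hence on the normal variety $\Theta$. So $\lambda$ is again semiample on $Z'^\nu$.

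Now let $Z'$ be arbitrary, and let $Z'^\nu\to\Theta$ be the contraction defined by $\lambda$. Each of its fibers lies in a class. So $\CR_Z$ induces a closed equivalence relation on $\Theta$, which is finite by Lemma \ref{relation}(iii). Let $\bar\Theta$ be the quotient. Up to a power of Frobenius, the map $Z'^\nu\to\bar\Theta$ factors through $Z'$. By \cite{CT}, $\lambda$ descends to the Stein factorization of $Z'\to\bar\Theta$. It is ample there, since it is ample on the finite cover $\Theta$. This completes the induction.

The kernel pair of the contraction of $Z$ lies in $\CR_Z$, since its closed points do. Together with Lemma \ref{relation}(iii), this gives the last assertion.
\end{proof}

\subsection{Construction of the models}

\begin{theorem}\label{models}
There is a normal projective flat model $\sS^*=\sS^*_\eK$ of $\Sh^*_{\eK,E}$ over $O_E$, on which a power of $\omega$ extends to an ample bundle, with the following property. The map $\bW^\sd\times\Spd C\to\Sh^*$ extends to a morphism
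\[
q\colon\Spf\big(W(A)\hot_{W(k)}O_C\big)\to\sS^* ,
\]
and $q$ identifies $\sS^*(\kappa)$ with the set of isomorphism classes in $\CY(\kappa)$. The prime-to-$p$ Hecke maps extend to finite morphisms.
\end{theorem}

\begin{proof}
The pair $(\mathfrak X,\lambda)$ is defined over the integers of a finite Galois extension $E_1$ of $E$. The bundle $\lambda$ is ample on the generic fiber and semiample on the special fiber. By Witaszek's theorem \cite[Thm.~1.1]{Wi}, it is semiample on $\mathfrak X$. Let $\mathfrak X\to\sS_1^*$ be the contraction. Sections of powers of $\lambda$ pull back to elements of $W(A)\hot O_C$ with no common zero. This gives $q$.

By Theorem \ref{semiample}, two points of $\bW(\kappa)$ with the same image in $\sS^*_1$ are isomorphic, and each isomorphism class has finite image. The class of a point over $h$ is the image of the scheme of pairs $(h',g)$ with $\bar a(h')=g\bar a(h)\phi(g)^{-1}$. This scheme is a $\bar\CD$-torsor over a fiber of the convolution map in (C1). That map is birational onto a Schubert variety, which is normal \cite[\S3]{AGLR}. So its fibers are connected. As $\bar\CD$ is connected, each class maps to one point. Finally, $q$ is surjective on $\kappa$-points, because these lift to points of $\Sh^*$.

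Thus two points of $\Sh^*(C)$ have the same specialization in $\sS_1^*$ exactly when their reductions in $\CY$ are isomorphic. A normal projective model is determined by this relation. So $\sS^*_1$ does not depend on the ordering of the embeddings of $L$. On the other hand, $\sS^*_1$ is determined by the metric on $\omega$ defined by $\lambda$. Up to a constant, this metric is determined by the Breuil--Kisin--Fargues modules of the points and by the ordering. An element of $\Gal(C/E)$ only changes the ordering. Hence $\Gal(E_1/E)$ acts on $\sS_1^*$. Let $\sS^*$ be the quotient, with the norm of $\lambda$ as ample bundle.

The reduction of a point of $\Sh^*(C')$ does not depend on an $\breve E$-embedding of $C$ in $C'$. So the inertia group acts trivially on $\sS_1^*(\kappa)$, and $\sS^*(\kappa)=\sS_1^*(\kappa)$. The Hecke maps preserve the shtuka, hence the metric. So they extend, and they are finite by ampleness.
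\end{proof}

Let $\sS\subset\sS^*$ be the complement of the closure of the boundary of $\Sh^*$. Let $f_1,\dots,f_r$ be automorphic forms which cut out the boundary of $\Sh^*$. Regard them as elements of $W(A)\hot C$, and expand them in a Schauder basis of $C$ over $\breve\Q_p$. Let $\mathfrak a\subset A$ be the ideal generated by the Witt components of all the coefficients. A geometric point $w$ of $\CW$ lies outside $\CI^\circ$ if and only if the $f_i$ vanish on $w\times\Spd C$, that is, if and only if $\mathfrak a$ vanishes at $w$. Put $\bW^\circ=\bW\setminus V(\mathfrak a)$.

\begin{lemma}\label{interior}
We have $q^{-1}(\sS)=\bW^\circ$.
\end{lemma}

\begin{proof}
If $w\in V(\mathfrak a)(\kappa)$, then $\Spd\kappa\times\Spd C\to\Sh^*$ is a boundary point which specializes to $q(w)$. Conversely, a point of $\sS^*\setminus\sS$ is the specialization of a boundary point. This comes from a point of $\bW(O^\flat_{C'})$ at which $\mathfrak a$ vanishes. Since $V(\mathfrak a)$ is a union of isomorphism classes, Theorem \ref{models} gives the claim.
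\end{proof}

\section{Properties of the models}

\subsection{Extension of shtukas}

\begin{lemma}\label{stab}
Let $w\in\bW^\circ(\kappa)$, with isocrystal $b$ and image $\zeta\colon\Spd\kappa\to\CI^\circ$. The automorphism sheaf of $\zeta$ is a discrete torsion-free subgroup $\Gamma_\zeta$ of $J_b(\Q_p)$. In particular, $w$ has no non-trivial automorphism in $\CY(\kappa)$.
\end{lemma}

\begin{proof}
The point $\zeta$ lifts to $\Sh$ over $\Spd\kappa\times\Spd C$. By Lemma \ref{etale} and $v$-descent, the map
\begin{equation}\label{unif}
\Spd\kappa\times_{\Bun_G}[\CF/K]\to\Spd\kappa\times\Sh
\end{equation}
is \'etale. It is a torsor under $\Aut(\zeta)$ over its image. So $\Aut(\zeta)$ is \'etale and separated over $\Spd\kappa$.

Let $\gamma$ be a rank one $C'$-point of $\Aut(\zeta)$. By \cite[Prop.~2.1.3]{PR} and \eqref{Spd}, it extends to a section over $\Spd O_{C'}$. Its value over the residue field is an element $j\in J_b(\Q_p)$. The sections $\gamma$ and $j$ agree on a non-empty open and closed subspace of the connected space $\Spd O_{C'}$. So $\gamma=j$, and $\Aut(\zeta)$ is a discrete subgroup of $J_b(\Q_p)$.

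Let $j\in\Gamma_\zeta$ have finite order. Choose a maximal torus $T\subset J_b$ containing $j$. Since $G$ is quasi-split, there is a cocharacter of $T$, conjugate to $\mu^{-1}$ in $G$, whose Galois average is $\nu_b$ \cite[Cor.~1.1.17]{KMS}. The flag which it defines is admissible \cite[Prop.~1.21]{RZ}, and is fixed by $j$. Together with $\zeta$, it gives an interior point of $\CX$ which is fixed by an element of $G(\Q_p)$ of the same order as $j$. As $K^p$ is neat, compact subgroups of $G(\Q_p)$ act freely on the interior of $\CX$. So $j=1$. Finally, $\Aut(w)$ is a compact subgroup of $\Gamma_\zeta$, hence is trivial.
\end{proof}

\begin{proposition}\label{shtuka}
The identification of the generic fibers extends to a monomorphism $\sS^\sd_{O_{\breve E}}\to\CS$. Property {\rm b)} holds.
\end{proposition}

\begin{proof}
Let $\mathfrak W=\bW^{\circ\sd}\times\Spd O_C$. It maps to $\CS$ by (C2), and to $\sS^\sd_{O_{\breve E}}$ by $q$. The second map is quasi-compact. It is surjective by Corollary \ref{torsor}, since valuations on the special fiber lift to the generic fiber. So it is a $v$-cover. We must show that the two maps define the same equivalence relation.

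By \cite[Prop.~2.2.7]{PR}, an isomorphism of shtukas between two points of $\mathfrak W(R,R^+)$ is an element of $\CG(W(R^\circ))$. So $\mathfrak W\times_\CS\mathfrak W$ is proper over $\mathfrak W\times_{\Spd O_{\breve E}}\mathfrak W$. It is therefore enough to compare the two relations on rank one geometric points. In characteristic $0$, both say that the images in $\Sh$ agree. In characteristic $p$, an isomorphism is a point of $\Iso(O_{C'})$, by \eqref{Spd}. By Theorems \ref{sep} and \ref{models}, one exists exactly when the images in $\sS$ agree. It is unique by Lemma \ref{stab}.

Composing with $\CS\to\Sht$ extends the shtuka over $\sS_{O_{\breve E}}$. It remains to descend it to $O_E$. The descent datum is given on the generic fiber, and it extends uniquely by the proof of \cite[Thm.~2.7.7]{PR}. That proof applies \cite[Prop.~2.7.6]{PR} to a flat integral perfectoid cover with ring $\tilde R^+=\tilde R^\circ$. It applies equally to the ring of continuous functions $\Gal(\breve E/E)\to\tilde R^+$.
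\end{proof}

\subsection{Local completions}

\begin{proposition}\label{compl}
Property {\rm c)} holds, and the prime-to-$p$ Hecke maps between the $\sS_\eK$ are finite \'etale.
\end{proposition}

\begin{proof}
Let $x\in\sS(k)$ be the image of $w_0\in\bW^\circ(k)$, with Frobenius $b$ and image $\zeta$ in $\CI$. The point $\zeta$ gives a map $\CM^{\rm int}_{\CG,b,\mu}=\Spd k\times_{\Bun_G}\Sht\to\CS$. It is a $\Gamma_\zeta$-torsor over its image. By Lemma \ref{stab}, the base point $x_0$ has trivial stabilizer in $\Gamma_\zeta$. So the formal completion $\widehat\CM$ at $x_0$ embeds in $\CS$. So does $\widehat\sS=\Spd\widehat\CO_{\sS,x}$, by Proposition \ref{shtuka}. We show that the two subobjects coincide.

Take a point of $\widehat\CM$ with values in $T=\Spa(R,R^+)$. After a $v$-cover, $T$ is a product of points, and the framed shtuka is given by an element $a\equiv b$ modulo $[\varpi]$, with the framing that lifts the identity \cite[\S3.4]{PR}. So the map $T\to\CS$ extends to $\Spd R^+$. By (C1) and \eqref{Spd}, it comes from a point $w\in\bW(R^+)$ whose reduction modulo $R^{\circ\circ}$ is isomorphic to $w_0$. Hence it factors through $\widehat\sS$.

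Conversely, a $T$-point of $\widehat\sS$ comes $v$-locally from a point $w\in\bW^\circ(R^+)$ whose reduction $\bar w$ over $\bar R=R^+/R^{\circ\circ}$ maps to $x$. Over $\bW^\circ$, the map $\Iso\to\bW^\circ\times_\sS\bW^\circ$ is integral and bijective on geometric points. So it is an isomorphism of perfect schemes, and $\bar w\simeq w_0$ in $\CY(\bar R)$.

We now introduce an auxiliary leg. The point $w$ defines a map $T'=\Spd R^+\times\Spd C\to\Sh$. The pull-back of the \'etale map \eqref{unif} to $T'$ is the sheaf of isomorphisms between $w$ and $\zeta$ in $\CI$. It has a section over $\Spd\bar R\times\Spd C$, which is the limit of the affinoids $T'_n=\{|\varpi|\le|p|^n\}$. The section extends to some $T'_n$. Since $T'_n\setminus\{\varpi=0\}\to T$ is a $v$-cover, our point lifts $v$-locally to $\CM^{\rm int}_{\CG,b,\mu}$.

To find the specialization of this lift, we may assume that $R^+=O_{C'}$. Then $T'_n$ is connected. By (C2), the specialization does not depend on the leg. So it is given by a continuous map from $|T'_n|$ to the discrete set $J_b(\Q_p)\,x_0$. Its value on the locus $\varpi=0$ is $x_0$. Hence the lift lies in $\widehat\CM$.

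The equality $\widehat\CM=\widehat\sS$ holds inside $\CS$, so it respects the shtukas. It is compatible with the Hecke maps. These are therefore isomorphisms on completed local rings, by \cite[Prop.~18.4.1]{SW}. They are finite by Theorem \ref{models} and Lemma \ref{interior}.
\end{proof}

\subsection{The extension property}\label{ss:ext}

Fix a prime $\ell\ne p$. After shrinking $K^p$, we may assume that it has a factor $K_\ell$ which is a uniform pro-$\ell$ group. Let $E'$ be a complete valued field over $\breve E$ with algebraically closed residue field, whose value group lies in $\Q$ and is not $\ell$-divisible. Normalize $v(p)=1$. For $x\in\Sh(E')$, the Galois group acts on the fiber of the $K_\ell$-tower through its quotient $\Z_\ell(1)$. Let $N(x)\in\mathrm{Lie}\,\eG(\Q_\ell)$ be the logarithm of this action, normalized by the tame character of $p$. It is well defined up to $K_\ell$-conjugacy, and is unchanged by finite extensions of $E'$.

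\begin{lemma}\label{tame}
{\rm(i)} There is a quasi-compact open subspace of the rigid space $\Sh$ which contains all points $x$, over all such $E'$, with $N(x)=0$.

{\rm(ii)} Let $U\subset\Sh$ be a quasi-compact open, and let $E'$ be discretely valued. Then the $N(x)$, for $x\in U(E')$, lie in finitely many $K_\ell$-conjugacy classes.
\end{lemma}

\begin{proof}
By \cite[Thm.~6.5]{dJ}, there is an alteration of $\sS^*$ which is a strictly semistable pair, on which the preimage of the boundary and of the special fiber is a divisor with normal crossings. The $K_\ell$-torsor is tame. Lift $x$ to a point $x'$ of the alteration; this requires a field extension of bounded degree. By Abhyankar's lemma,
\[
N(x)=\sum\nolimits_iv(t_i(x'))N_i .
\]
Here the $t_i$ are the local equations of the branches at the specialization of $x'$, and the tuple $(N_i)$ belongs to a finite list up to conjugacy. For the vertical branches, $v(t_i(x'))$ is bounded. For the horizontal branches, it is bounded exactly when $x$ stays in a quasi-compact open of $\Sh$. This gives (ii).

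Suppose that (i) fails. Then the rational solutions of one of the equations $\sum v_iN_i=0$, with $v_i\ge0$ and with bounded vertical part, are unbounded. So $\sum n_iN_i=0$ for some integers $n_i\ge0$, not all zero, supported on the horizontal branches. Take an arc in the generic fiber which meets these branches with multiplicities $n_i$. It approaches the boundary and has trivial monodromy. This is impossible, because a punctured disc with trivial monodromy lifts to the bounded domain, and so extends into the interior.
\end{proof}

\begin{proposition}\label{NOS}
Let $E'$ be discretely valued, and let $x\in\Sh(E')$ satisfy $N(x)=0$. Then $x\in\sS(O_{E'})$. In particular, property {\rm a)} holds.
\end{proposition}

\begin{proof}
After a finite extension, $x$ lifts to the $K_\ell$-tower. Let $\tilde E$ be the completed fixed field of a pro-$\ell$ Sylow subgroup of the absolute Galois group of $E'F_1$. It is perfectoid, with Galois group $\Z_\ell$, and its value group is not $\ell$-divisible.

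The torsor of Corollary \ref{torsor} at $x$ is given by a continuous cocycle of $\Z_\ell$ with values in $\CD$. The congruence subgroups of $\CD$ modulo $(p,[t])^n$ give a complete filtration whose graded pieces are $\mathbb F_p$-vector spaces. So the cocycle is trivial on an open subgroup. After a finite extension of $\tilde E$, we obtain $w\in\bW(O_{\tilde E}^\flat)$ over $x$, together with lifts to all levels of the $K_\ell$-tower.

We keep $w$ and move the leg. Let $F_1^\flat\to\tilde E^\flat$ be the $k$-linear map $t\mapsto t^{1/p^n}$. It defines a new untilt $\tilde E_n$, and $w$ defines a point $x_n\in\Sh^*(\tilde E_n)$. This point has the same image in $\CI$ as $x$, so it is interior. It lifts to the $K_\ell$-tower, so $N(x_n)=0$.

Suppose that $x\notin\sS(O_{E'})$. By Lemma \ref{interior}, $|f(w)|<1$ for all $f\in\mathfrak a$. With $|p|$ fixed, the value of $[f]$ at $x_n$ has absolute value $|f(w)|^{p^n}$, which tends to $0$. By the definition of $\mathfrak a$, it follows that $f_i(x_n)\to0$ for all $i$. So the $x_n$ leave every quasi-compact open of $\Sh$. This contradicts Lemma \ref{tame}(i).

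For a), an $R[1/p]$-point of the tower extends uniquely to an $R$-point of each $\sS^*_\eK$. To see that it lies in $\sS_\eK$, we may replace $R$ by a complete extension with algebraically closed residue field. The first assertion then applies.
\end{proof}

This proves Theorem \ref{main} for triples of induced type.

\subsection{Completion of the proof of Theorem \ref{main}}\label{ss:end}

Let $(\eG_0,X_0,\CG_0)$ be arbitrary, and choose $(\eG,X,\CG)$ as in Lemma \ref{embed}. For $\eK_0\subset\eK$, the map from $\Sh^*_{\eK_0}(\eG_0,X_0)$ to $\Sh^*_\eK(\eG,X)$ is finite, and the preimage of the boundary is the boundary. Let $\sS^*_{\eK_0}$ be the normalization of $\sS^*_\eK$ in $\Sh^*_{\eK_0}(\eG_0,X_0)_E$. It does not depend on $K^p$, and assertion (i) follows from Theorem \ref{models}.

Let $\sS_{\eK_0}$ be the preimage of $\sS_\eK$. We use two results of \cite[\S4.1]{DHKZ}, which hold for arbitrary Shimura data. First, if Conjecture \ref{conj} holds for a datum with a stabilizer group scheme, then it holds for each subdatum with the induced stabilizer group scheme, which may be disconnected (\cite[Thm.~4.1.8]{DHKZ}, following \cite[\S4.8]{PR}). Second, if it holds for a stabilizer group scheme, then it holds for its neutral component \cite[Thm.~4.1.12]{DHKZ}. In both cases the new models are the normalizations of the old ones. Hence the $\sS_{\eK_0}$ satisfy Conjecture \ref{conj}.

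It remains to show that $\sS_{\eK_0}$ equals the complement $\sS'$ of the closure of the generic boundary. Clearly $\sS_{\eK_0}\subset\sS'$. By going-down for finite maps of normal schemes, the formation of $\sS'$ commutes with the Hecke maps. So we may shrink the level as in \S\ref{ss:ext}, and the tube $U$ of the special fiber of $\sS'$ is a quasi-compact open of the interior which is stable under $\eG_0(\Q_\ell)$.

Let $x$ be a point of $U$ defined over a finite extension of $E$. By Grothendieck's monodromy theorem, $N(x)\in\mathrm{Lie}\,\eG_0(\Q_\ell)$ is nilpotent. Choose a finite extension $E'$ of $\breve E$ over which $x$ is defined and the Galois group acts through $\exp(\Z_\ell\,\ell^cN(x))$, with $c$ large. By the Jacobson--Morozov theorem, conjugation by some $g\in\eG_0(\Q_\ell)$ multiplies $N(x)$ by $\ell^2$. The corresponding Hecke translates of $x$ are again $E'$-points of $U$, and their monodromy operators are $\ell^{2n}N(x)$ for $n\ge0$. Lemma \ref{tame}(ii) forces $N(x)=0$. By Proposition \ref{NOS}, $x$ specializes into $\sS_{\eK_0}$. Every closed point of the special fiber of $\sS'$ is the specialization of such an $x$. So $\sS'=\sS_{\eK_0}$, and the proof is complete. \qed

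\end{document}
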